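\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\title[Eventual regularization for the 3D Muskat problem]{Eventual regularization for the 3D Muskat problem: a slope bound is neither needed nor enough}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a bounded classical solution of the stable 3D Muskat problem which exists up to time $2000\osc f(0,\cdot)$ exists for all time. No quantitative slope bound and no periodicity are assumed, and the time is optimal up to the constant. In the opposite direction, we construct stationary weak solutions whose interface is a nonflat Lipschitz cone. Thus a slope bound alone does not force a weak solution to become regular, either instantly or eventually.
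\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Muskat equation for $f:[0,T]\times\R^2\to\R$,
\begin{equation}\label{e:f}
\partial_t f(t,x)=\int_{\R^2}\frac{\delta_hf(t,x)-\nabla f(t,x)\cdot h}{(\delta_hf(t,x)^2+|h|^2)^{3/2}}\,dh,\qquad \delta_hf(t,x)=f(t,x+h)-f(t,x),
\end{equation}
with a principal value at infinity. It describes two fluids of equal viscosity in a porous medium \cite{Mus}. The density, velocity and pressure satisfy
\begin{equation}\label{e:ipm}
\partial_t\varrho+\nabla\cdot(\varrho u)=0,\qquad u+\nabla P+\varrho e_3=0,\qquad\nabla\cdot u=0,\qquad X=(x,x_3)\in\R^3,
\end{equation}
where $\varrho=\varrho_1$ above the graph of $f$ and $\varrho=\varrho_2>\varrho_1$ below it. The passage from \eqref{e:ipm} to \eqref{e:f} is carried out in \cite{CG07}. The equation is invariant under $f\mapsto r^{-1}f(rt,rx)$.

Local well-posedness holds in subcritical Sobolev spaces \cite{CG07,MP} and for $C^1$ data \cite{CNX}, and the $L^\infty$ norm obeys a maximum principle \cite{CG09}. Global solutions exist for data of small or medium size in critical norms \cite{CCGRS,Cam19,AN,GL}. In particular, Cameron \cite{Cam20a} proved global well-posedness for slopes less than $5^{-1/2}$. Large solutions can turn over in finite time \cite{CCFGL} and then lose smoothness \cite{CCFG}.

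For data of arbitrary size, Cameron \cite{Cam20b} showed that a periodic classical solution with values in $[0,1]$ is global, provided its slope stays below $L\ge2$ up to a time $T^*(L)\le CL^5\ln L$. We know of no later improvement of this theorem.

It is also natural to ask what a slope bound gives by itself. In 2D, Constantin, Gancedo, Shvydkoy and Vicol \cite{CGSV} proved that solutions stay regular while the slope is bounded and uniformly continuous. They conjectured that the optimal theory should involve only boundedness of the slope. Lipschitz data are known to be smoothed when the slope is not too large or does not oscillate too much locally \cite{Cam19,Cam20a,XCCHN,GGHP}. Persistent corners are known for the one-phase problem \cite{APW}, but to our knowledge no persistent singularity of a Lipschitz interface was known for \eqref{e:ipm}.

\section{Main Results}

A \emph{classical solution} on $[0,T]$ is a solution $f\in C^1([0,T]\times\R^2)$ of \eqref{e:f} with $\sup_t\|f(t,\cdot)\|_{C^{1,\gamma}(\R^2)}<\infty$ for some $\gamma\in(0,1)$. The size of this norm never enters our estimates. A global classical solution is one that is classical on every $[0,T]$.

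\begin{theorem}\label{t:global}
Let $f$ be a classical solution of \eqref{e:f} on $[0,T^*]$, where
\[
T^*=2000\,\osc f(0,\cdot).
\]
Then $f$ has a unique extension to a global classical solution.
\end{theorem}

Only the constant can be improved. The turning solutions of \cite{CCFGL} may be viewed as solutions of \eqref{e:f} that do not depend on $x_2$. After rescaling, they give a $c_0>0$ and, for each $M>0$, a solution with initial oscillation $M$ whose slope blows up at time $c_0M$.

As in \cite{Cam20b}, we prove that the solution flattens and then appeal to \cite{Cam20a}.

\begin{theorem}\label{t:flat}
Let $f$ be a classical solution of \eqref{e:f} on $[0,T]$, $T>0$, and let $M=\osc f(0,\cdot)$. If $T\ge1800M$, then
\[
\|\nabla f(T,\cdot)\|_{L^\infty}\le\frac{9M}{T}.
\]
\end{theorem}

The method of moduli of continuity is due to Kiselev, Nazarov and Volberg \cite{KNV}. The use of a modulus with a shrinking jump $j(t)$ at the origin comes from \cite{Kis,Cam20b}. The new point is that no ellipticity is needed below the scale $j$. There we use only the second order contact with the modulus. Above that scale, the modulus itself makes the equation elliptic with absolute constants.

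So the Lipschitz hypothesis of \cite{Cam20b} can be dropped. Our last theorem shows that, for weak solutions, it cannot take the place of boundedness.

\begin{theorem}\label{t:cone}
For every sufficiently large integer $m$ there is a Lipschitz function $f\not\equiv0$ on $\R^2$, positively homogeneous of degree one and invariant under rotation by $2\pi/m$, with the following property. Let $\varrho=\varrho_1$ above the graph of $f$ and $\varrho=\varrho_2$ below it. Then there are $u\in\bigcap_{p<\infty}L^p_{loc}(\R^3)$, homogeneous of degree zero, and $P$, homogeneous of degree one, such that $(\varrho,u,P)$ is a time independent distributional solution of \eqref{e:ipm}.
\end{theorem}

Such an $f$ is not differentiable at the origin. Informally, its graph has $m$ ridges and $m$ valleys separated by nearly vertical walls. Gravity tends to level them, but the resulting flow also stretches them vertically. The two effects balance when $\max f/|x|$ is near $\sinh y^*$, where
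\[
Q(y^*)=0,\qquad Q(y):=y\tanh y-1,\qquad y^*\approx1.2.
\]
The same function $Q$ defines the Alt--Caffarelli cone \cite{AC}. We find the cone by a degree argument. Our reference curves have the shape of the explicit planar fingers of Jacquard and S\'eguier \cite{JS,How}.

\begin{remark}
We do not prove that the cones are smooth away from the vertex. We also do not decide whether a \emph{smooth} solution can form a singularity while its slope stays bounded. By Theorem \ref{t:global}, a bounded solution could only do so by time $T^*$.
\end{remark}

\section{Necessary Lemmas}

Let $\Phi(\alpha,\beta)=(\alpha-\beta)(1+\alpha^2)^{-3/2}$. The integrand in \eqref{e:f} is $|h|^{-2}\Phi(\delta_hf/|h|,\nabla f\cdot h/|h|)$, and
\begin{equation}\label{e:Phi}
\partial_\alpha\Phi=\frac{1-2\alpha^2+3\alpha\beta}{(1+\alpha^2)^{5/2}}\ge0.7\qquad\text{for }|\alpha|\le0.26,\ |\beta|\le\tfrac1{200}.
\end{equation}

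\begin{lemma}\label{l:compare}
Let $f,g$ be classical solutions on $[0,T]$.
\begin{enumerate}
\item[(a)] Any sequence $f(t,x+x_n)$ has a subsequence converging locally uniformly, with its spatial gradient, to a classical solution.
\item[(b)] $\osc f(t,\cdot)$ is nonincreasing.
\item[(c)] If $|\nabla f|,|\nabla g|\le\frac1{200}$, then $\|f(t,\cdot)-g(t,\cdot)\|_{L^\infty}$ is nonincreasing.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding $\nabla f\cdot h/|h|^3$ to the integrand for $|h|>1$ does not change the principal value, and makes the integrand $O(\min\{|h|^{\gamma-2},|h|^{-3}\})$. So $\partial_tf$ is bounded, and by interpolation $\nabla f$ is H\"older in $(t,x)$. Part (a) follows from Arzel\`a--Ascoli and dominated convergence in the time integrated equation.

For (b) and (c) it suffices to show that $\sup_x(f-g)$ never exceeds its initial value, where $g=0$ in (b). Suppose it does. By (a), after passing to limits of translates, $f-g-\kappa t$ attains its maximum at a positive time for some $\kappa>0$. At that point $\partial_t(f-g)\ge\kappa$, $\nabla f=\nabla g$ and $\delta_hf\le\delta_hg$. But then the integrand for $f$ is at most that for $g$, trivially in (b) and by \eqref{e:Phi} in (c). This is a contradiction.
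\end{proof}

For the rest of this section, $f$ is a classical solution on $[0,T]$ with $T\ge1800$ and $\osc f(t,\cdot)\le1$. Put
\[
\nu=\frac9T\le\frac1{200},\qquad R=\frac2\nu,\qquad j(t)=\Big(1-\frac tT\Big)^2,\qquad\omega_0(r)=1-\Big(1-\frac rR\Big)_+^2 .
\]
Then $\omega_0$ is concave and $0\le\omega_0'\le\nu$. Our modulus is
\begin{equation}\label{e:omega}
\omega(t,\xi)=j(t)+\omega_0(\rho),\qquad\rho=\sqrt{|\xi|^2+j(t)^2}.
\end{equation}

\begin{lemma}[Breakthrough]\label{l:break}
Suppose that $\delta_\xi f(t,x)\le\omega(t,\xi)$ fails somewhere on $[0,T]$. Then, after replacing $f$ by a limit of translates, there are $t_0\in(0,T)$ and $\xi$ with $\rho<R$ such that at time $t_0$
\begin{equation}\label{e:cross}
\delta_hf(x)\le\omega(h)\ \ \forall x,h,\qquad f(\xi)-f(0)=\omega(\xi),\qquad\partial_t\omega(\xi)\le\partial_tf(\xi)-\partial_tf(0).
\end{equation}
\end{lemma}

\begin{proof}
The function $t\mapsto\sup_{x,\xi}(\delta_\xi f-\omega)$ is continuous and is negative at $t=0$. So it has a first zero $t_0\in(0,T)$. Let $(x_n,\xi_n)$ be a maximizing sequence at $t_0$. Since $\omega=1+j(t_0)>1$ when $\rho\ge R$, we may assume that $\xi_n\to\xi$ with $\rho<R$. Translate by $x_n$ and use Lemma \ref{l:compare}(a). The limit satisfies $\delta_hf\le\omega$ for $t\le t_0$, with equality at $(t,x,h)=(t_0,0,\xi)$. This gives \eqref{e:cross}.
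\end{proof}

Assuming \eqref{e:cross}, we suppress $t_0$ and write $A(h)=\delta_hf(\xi)$, $B(h)=\delta_hf(0)$ and $p=\nabla\omega(\xi)$.

\begin{lemma}\label{l:growth}
We have $\nabla f(\xi)=\nabla f(0)=p$, $|p|\le\nu$, and
\[
A\le B,\qquad A-p\cdot h\le\frac{\nu|h|^2}{2\rho},\qquad B-p\cdot h\ge-\frac{\nu|h|^2}{2\rho}.
\]
Moreover $|A|,|B|\le0.26|h|$ for $|h|\ge4j$.
\end{lemma}

\begin{proof}
By \eqref{e:cross}, $B-A=\omega(\xi)-\delta_\xi f(h)\ge0$, $A\le\omega(\xi+h)-\omega(\xi)$ and $B\ge\omega(\xi)-\omega(\xi-h)$. This identifies the gradients. The concavity of $\omega_0$ and of the square root gives
\[
\omega(\xi+h)-\omega(\xi)\le\omega_0'(\rho)\frac{2\xi\cdot h+|h|^2}{2\rho}\le p\cdot h+\frac{\nu|h|^2}{2\rho}.
\]
Finally, $|A|,|B|\le\omega(h)\le j+\nu(|h|+j)$.
\end{proof}

\begin{lemma}\label{l:double}
We have
\[
\int_{|h|>4j}\frac{B-A}{|h|^3}\,dh\ge\frac{0.57}{\rho}\Big(j+\frac{\rho^2}{R^2}\Big).
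\]
\end{lemma}

\begin{proof}
Let $D=B-A\ge0$ and $S=j+\rho^2/R^2$. For every $h$,
\[
D(h)+D(h+\xi)=2\omega(\xi)-\delta_{2\xi}f(h)\ge2\omega(\xi)-\omega(2\xi)\ge j+2\omega_0(\rho)-\omega_0(2\rho)\ge S.
\]
In the last step, with $s=\rho/R$, the quantity $2\omega_0(\rho)-\omega_0(2\rho)$ equals $2s^2$ for $s\le\frac12$ and $4s-2s^2-1\ge s^2$ for $\frac12\le s\le1$. If $|z|>4j+|\xi|/2$, then $4j<|z\pm\xi/2|\le|z|+|\xi|/2$. Hence
\[
2\int_{|h|>4j}\frac{D}{|h|^3}\,dh\ge S\int_{|z|>4j+|\xi|/2}\frac{dz}{(|z|+|\xi|/2)^3}\ge\frac{3\pi S}{2(4j+|\xi|)}\ge\frac{3\pi S}{2\sqrt{17}\rho}.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{t:global} and \ref{t:flat}}

\begin{proof}[Proof of Theorem \ref{t:flat}]
By Lemma \ref{l:compare}(b) and scaling, we may take $M=1$. Suppose that \eqref{e:cross} occurs, and compute $\partial_tf(\xi)-\partial_tf(0)$ from \eqref{e:f}.

For $|h|\le4j$, Lemma \ref{l:growth} bounds the difference of the two integrands above by $\nu/(\rho|h|)$. This region therefore contributes at most $8\pi\nu j/\rho\le0.126j/\rho$. For $|h|>4j$, Lemma \ref{l:growth} and \eqref{e:Phi} bound the difference by $-0.7(B-A)/|h|^3$. By Lemma \ref{l:double},
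\[
\partial_tf(\xi)-\partial_tf(0)\le-\frac14\Big(\frac j\rho+\frac\rho{R^2}\Big)\le-\frac{\sqrt j}{2R}=-\frac{\nu\sqrt j}4 .
\]
On the other hand,
\[
\partial_t\omega=j'\Big(1+\omega_0'(\rho)\frac j\rho\Big)\ge-\frac{2(1+\nu)}9\nu\sqrt j>-\frac{\nu\sqrt j}4 ,
\]
which contradicts \eqref{e:cross}. Thus $\delta_\xi f(T,x)\le\omega(T,\xi)=\omega_0(|\xi|)\le\nu|\xi|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
We use \cite[Theorems 1.1 and 1.2]{Cam20a}: bounded data of slope less than $5^{-1/2}$ give a global bounded solution, which attains its data uniformly, has nonincreasing maximal slope, and is classical for positive times with $|\nabla^2f|\le C/t$.

Let $M=\osc f(0,\cdot)$, which we may assume is positive. By Theorem \ref{t:flat}, $f$ and all of its classical extensions have slope at most $\frac1{200}$ for $t\ge1800M$. Let $g$ be the global solution starting from $f(1800M,\cdot)$ at time $1800M$. By Lemma \ref{l:compare}(c), $f=g$ on $[1800M,2000M]$, so $g$ extends $f$. By the same lemma, every other classical extension equals $g$.
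\end{proof}

\section{An Equation for the Cone}

It is enough to prove Theorem \ref{t:cone} for $\varrho_1=0$ and $\varrho_2=1$. Put $\phi=-P-x_3/2$. The last two equations of \eqref{e:ipm} become
\begin{equation}\label{e:phi}
u=\nabla\phi-(\varrho-\tfrac12)e_3,\qquad\Delta\phi=\partial_3\varrho .
\end{equation}
The normal velocity of a smooth interface is then the average of the two one-sided normal derivatives of $\phi$. Normal derivatives on the interface will always mean this average.

\subsection{The potential}
Write $X=|X|(\cos\theta,\sin\theta,\sinh y)/\cosh y$, and set $(\Theta,Y)=(m\theta,my)$. Let $\Gamma=\{Y=\mathcal Y(\Theta)\}$ be a Lipschitz graph in the cylinder $(\R/2\pi\mathbb Z)\times\R$. We assume that it is invariant under the mirror map $(\Theta,Y)\mapsto(-\Theta,Y)$ and the antipodal map $(\Theta,Y)\mapsto(\Theta+\pi,-Y)$. It determines the Lipschitz cone
\[
f(x)=|x|\sinh\big(\mathcal Y(m\theta)/m\big).
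\]
Let $d\mu=\mathcal N^{-1}\sech^2y\,d\Theta$ on $\Gamma$, with $\mathcal N$ chosen so that $\mu$ has mass one. For $\phi=\frac{\mathcal N}{4\pi m}|X|\,b(\Theta,Y)$, the equation $\Delta\phi=\partial_3\varrho$ reads, off the vertical axis,
\begin{equation}\label{e:b}
(\partial_\Theta^2+\partial_Y^2)b+2m^{-2}\sech^2y\;b=-4\pi\mu .
\end{equation}

We solve \eqref{e:b} by Fourier series in $\Theta$. The homogeneous solutions are $e^{\pm kY}(mk\mp\tanh y)$ for the mode $k\ge1$, and $\tanh y$ and $Q(y)$ for the mode zero. Bars will denote the point of integration, and we put $h=\bar Y-Y$ and $\vartheta=\Theta-\bar\Theta$. For the zero mode we take
\[
b_0=-m\int\sgn(y-\bar y)\big(\tanh\bar y\;Q(y)-\tanh y\;Q(\bar y)\big)\,d\mu ,
\]
which is even and bounded by the symmetry of $\mu$. This gives the bounded solution
\begin{equation}\label{e:bformula}
b=\int G_0\,d\mu+b_1+B(Y),\qquad b_1=\int G_1\,d\mu ,
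\end{equation}
where
\begin{align*}
G_0&=-\log(\cosh h-\cos\vartheta)=\log2-|h|+2\sum_{k\ge1}k^{-1}e^{-k|h|}\cos k\vartheta,\\
G_1&=2\sum_{k\ge1}k^{-1}r_ke^{-k|h|}\cos k\vartheta,\qquad r_k=\frac{mk|\tanh y-\tanh\bar y|+1-\tanh y\tanh\bar y}{m^2k^2-1},
\end{align*}
and $B'(Y)=U(y)$ with
\begin{equation}\label{e:U}
U(y)=\int\sgn(y-\bar y)\big(1-\tanh\bar y\;Q'(y)+\sech^2y\;Q(\bar y)\big)\,d\mu .
\end{equation}
For $h\ne0$, the $r_k$ and their first two $Y$-derivatives are uniformly bounded. Also $r_ke^{-k|h|}$ is $C^1$ across $h=0$, and
\begin{equation}\label{e:rk}
|\partial_Y^i(r_ke^{-k|h|})|\le Cm^{-2}k^{i-2}(1+k|h|)e^{-k|h|},\qquad i=0,1,2 .
\end{equation}

\subsection{Curves near a great circle}
We map the cylinder conformally into an auxiliary unit sphere by $Z=(\cos\Theta,\sin\Theta,\sinh Y)/\cosh Y$. Let $\mathcal X$ be the space of $w\in C^{1,1/2}(\R/2\pi\mathbb Z)$ with $w(-\sigma)=w(\sigma)=-w(\sigma+\pi)$. We regard $w$ as a function of $\xi=(\xi_2,\xi_3)=(\sin\sigma,\cos\sigma)$ and extend it homogeneously of degree one. Let $\Gamma$ be the radial projection of the graph $\{(w(\xi),\xi)\}$ to the sphere. It has the two symmetries above. Put
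\[
q=\partial_3w,\qquad N=(-1,\partial_2w,q),\qquad n=\frac{q\cosh Y}{|N|},\qquad\D w=w''+w .
\]
Then $N$ is normal to $\Gamma$, and $n$ is the $Y$-component of the unit normal. We have
\begin{equation}\label{e:Dw}
\partial_\sigma(\partial_2w)=\D w\cos\sigma,\qquad\partial_\sigma q=-\D w\sin\sigma .
\end{equation}
Define the height $Y_1=my_1$ of $\Gamma$ by $a:=w(0)=1/\sinh Y_1$.

Given $\delta,\kappa\in(0,\frac1{10}]$, let $\OO\subset\mathcal X$ be the open set on which $a>0$ and, everywhere on $\Gamma$,
\begin{equation}\label{e:O}
\text{(i) }|y_1-y^*|<\kappa,\qquad\text{(ii) }|\partial_2w|<\delta,\qquad\text{(iii) }a^2<n<p_+(Y):=\frac{4\cosh(3Y/4)}{\cosh(3Y_1/4)} .
\end{equation}
For $w\in\overline\OO$, the curve $\Gamma$ is a graph over $\Theta$ with slope at most $a^{-2}$, so $b$ is defined.

Since $1-Z\cdot\bar Z=(\cosh h-\cos\vartheta)/(\cosh Y\cosh\bar Y)$ and $\mu$ is antipodally symmetric,
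\[
b=-\int\log|Z\times\bar Z|\,d\mu+H+\text{const},\qquad H:=B(Y)-\log\cosh Y+b_1 .
\]
The cone is stationary when the following function of $\sigma$ vanishes:
\begin{equation}\label{e:V}
\V[w]:=-N\cdot\nabla_{S^2}b=-\int\frac{(Z\cdot\bar Z)(N\cdot\bar Z)}{1-(Z\cdot\bar Z)^2}\,d\mu-N\cdot\nabla_{S^2}H .
\end{equation}
It has the same symmetries as $w$. The spherical arclength is $d\ell=|N|\,d\sigma/(1+w^2)$, so the conformally invariant flux through $\Gamma$ is
\begin{equation}\label{e:flux}
\partial_{\rm normal}b\;d\ell=-\frac{\V\,d\sigma}{1+w^2}.
\end{equation}

We will solve a viscous version of $\V=0$ using the homotopy
\begin{equation}\label{e:H}
\varepsilon\D w+\tau\V[w]+(1-\tau)\T[w]=0,\qquad0\le\tau\le1,
\end{equation}
where
\[
\T[w]=\hat a\cos\sigma-w,\qquad\hat a=2^{(y^*-y_1)/\kappa}a .
\]
The parameters are chosen in the order $\delta$ small, $\kappa$ small, $m$ large, $\varepsilon$ small. The constants $c,C$ and those implicit in $\approx$ and $O(\cdot)$ are absolute. Constants $c_m,C_m$ may depend on everything except $w,\tau,\varepsilon$. Finally, $o(1)$ refers to $m\to\infty$, uniformly for $w\in\overline\OO$.

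\section{Lemmas for the Cone}

Let $d=Y_1-|Y|$ denote the depth below the tips of $\Gamma$. On the upper half of $\Gamma$ we use the coordinate $s$ and the even function $g$ given by
\[
w(as,1)=ag(s),\qquad\text{so that}\qquad(g(s),s)=r(\cos\Theta,\sin\Theta),\quad r=\frac{\sinh Y_1}{\sinh Y}.
\]
Antipodal points are given the same $s$, and $\br s=\sqrt{1+s^2}$.

\begin{lemma}\label{l:shape}
Let $w\in\overline\OO$.
\begin{enumerate}
\item[(a)] $q=a(g-sg')=o(1)$, $g(0)=1$, $|g'|\le\delta$, $g>0$, $r\approx\br s$, $d\ge-1$, and $d\mu\approx d\Theta$.
\item[(b)] $\Gamma\cap\{d\ge4\}$ consists of two walls $\Theta=\pm(\frac\pi2-\eta(Y))$, where $\eta$ is odd and $p:=\eta'=n/\sqrt{1-n^2}$. On them $p+|\eta|+|\partial_2w|\le Ce^{-3d/4}$.
\item[(c)] $\mu\{d\ge l\}\le Ce^{-3l/4}$, $g\le C\br s^{1/4}$, and $\mu\{|s|\ge l\}\le Cl^{-3/4}$. The sets $\{|s|\le1\}$ and $\{1\le|s|\le2\}$ have measure at least $c$.
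\item[(d)] The inequalities \textup{(iii)} are strict where $d\le d_0:=\log\frac1{4\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (iii), $0<q/|N|\le4/\cosh(3Y_1/4)$. Since $w(\xi_2,0)=0$ and $q>0$, we get $g>0$. By (ii), $|g-1|\le\delta|s|$, so $r\approx\br s$ and $r^2\ge1/(1+\delta^2)$. The rest of (a) is immediate.

We have $2e^{-3d/4}\le p_+\le8e^{-3d/4}$, so $n<\frac12$ where $d\ge4$. Also $r$ is increasing for $s\ge1$. This gives the two walls and the bound on $p$. Integrating from $Y=0$ gives
\[
|\cos\Theta|\le|\eta|\le C\min\{1,|Y|\}e^{-3d/4}.
\]
Euler's identity $\cos\Theta=\partial_2w\sin\Theta+q\sinh Y$ then bounds $\partial_2w$, which proves (b).

The same bound on $\eta$ gives the first claim of (c). It also gives $g=r\cos\Theta\le Ce^{d/4}\le Cr^{1/4}$. The remaining claims follow from $\cot\Theta=g/s$.

For (d), write $n=\coth Y\,(g-sg')/(r|N|)$. We have $|g-sg'-1|\le2\delta r$ and $1\le|N|\le2$. Where $d\le d_0$ we also have $r=e^d+o(1)$ and $2\delta\le e^{-d}/2$. Hence $\frac14e^{-d}-o(1)\le n\le\frac32e^{-d}+o(1)$ there, which implies (d).
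\end{proof}

\begin{lemma}\label{l:H}
Let $w\in\overline\OO$, and put $\lambda=\sech^2y_1\,Q(y_1)$, so that $\lambda$ is comparable to $y_1-y^*$ and has the same sign.
\begin{enumerate}
\item[(a)] $\|U\|_{C^1[-2,2]}\le C$, $U\ge cy$ on $[0,y_1]$, and $U'\ge c$ on $[0,\frac12]$.
\item[(b)] $\|b_1\|_{C^2}\le Cm^{-2}$.
\item[(c)] Fix $S$. At points of $\Gamma$ with $Y>0$ and $|s|\le S$, the derivatives of $H$ in $(\Theta,Y)$ satisfy $\nabla H=(0,\lambda)+o(1)$ and $\nabla^2H=o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bracket in \eqref{e:U} vanishes to second order at $y=\bar y$. So the integrand and its $y$-derivative are locally Lipschitz. By Lemma \ref{l:shape}(c), replacing $\mu$ by two equal masses at $\bar y=\pm y_1$ changes $U$ by $O(1/m)$ in $C^1$. Thus
\[
U=\tanh y_1\;Q'+O(1/m)\qquad\text{in }C^1[-y_1,y_1].
\]
Now $U$ is odd, $Q'=\tanh y+y\sech^2y$, and $Q''=-2\sech^2y\,Q$. This gives (a), and also $U(y_1)=1+\lambda+o(1)$.

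By \eqref{e:rk}, $\|b_1\|_{C^1}\le Cm^{-2}$. The kernel $G_0+|h|$ has only a logarithmic singularity and $d\mu\le Cd\Theta$, so $\|b-b_0\|_{C^{1/2}}\le C$. Since $\Delta b_1=-2m^{-2}\sech^2y\,(b-b_0)$, the Schauder estimate gives (b).

Part (c) follows, because $H-b_1$ has $Y$-derivative $U(Y/m)-\tanh Y$.
\end{proof}

\begin{lemma}\label{l:reg}
The map $\V:\overline\OO\to C^0$ is continuous, with $\|\V[w]\|_{C^0}\le C_m(1+\|w\|_{C^{1,1/2}})$. For fixed $\varepsilon$, the solutions $w\in\overline\OO$ of \eqref{e:H} form a bounded set in $C^2$. They belong to $C^3$, and $\V[w]$ may be differentiated under the integral sign.
\end{lemma}

\begin{proof}
The set $\overline\OO$ is bounded in $C^1$, and $d\mu\le C_md\bar\sigma$. With $z=|\sin(\bar\sigma-\sigma)|\approx|Z\times\bar Z|$, the kernel in \eqref{e:V} is at most $C\|w\|_{C^{1,1/2}}z^{-1/2}$. Together with Lemma \ref{l:H}, this gives the first claim. For a solution, interpolation yields $\varepsilon\|w''\|_{C^0}\le C_m(1+\|w''\|_{C^0}^{1/2})$, which is the $C^2$ bound.

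For $w\in C^2$ the kernel is continuous, and its $\sigma$-derivative is bounded by a multiple of $z^{-1}$. Hence $\V\in C^{1/2}$, and so $w\in C^{2,1/2}$. Taylor's formula now improves the bound on the derivative of the kernel to $z^{-1/2}$. Hence $\V\in C^1$ and $w\in C^3$.
\end{proof}

The next three lemmas show that \eqref{e:H} has no solution on $\partial\OO$.

\begin{lemma}[The walls]\label{l:wall}
A solution $w\in\overline\OO$ of \eqref{e:H} satisfies \textup{(iii)} strictly.
\end{lemma}

\begin{proof}
Suppose that equality holds at some point. By symmetry and Lemma \ref{l:shape}(d), we may assume that it lies on the wall $\Theta=\frac\pi2-\eta(Y)$, with $Y\ge0$ and $d\ge d_0$. Taking $\delta$ small makes $d_0$ as large as we like. Put $\beta=e^{-3d/4}$. There are two cases.

In the \emph{upper case}, $p$ is touched from above by $p_+/\sqrt{1-p_+^2}$, so $p\approx\beta$ and $0\le p'\le C\beta$. In the \emph{lower case}, $p$ has a minimum, with $p\le Ce^{-2d}$ and $p'=0$.

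Let $F=b_\Theta+p\,b_Y$ be the flux per unit height along the wall, and let $L=\frac d{dY}+2\tanh Y$. We claim that
\begin{equation}\label{e:claim}
LF\ge ce^{-d}\ \text{ in the upper case},\qquad LF\le-ce^{-d}\ \text{ in the lower case}.
\end{equation}
With $G=G_0+G_1$ we have $F=Up+\int(G_\Theta+pG_Y)\,d\mu$, and
\begin{equation}\label{e:LG}
L(G_\Theta+pG_Y)=(\partial_Y+2\tanh Y)G_\Theta+p(G_{YY}-G_{\Theta\Theta})-p^2G_{\Theta Y}+(p'+2p\tanh Y)G_Y .
\end{equation}

\emph{Step 1: the region $|h|>\frac12$.} The term $-|h|$ of $G$ contributes $O(\beta)\int_{|h|>1/2}\sgn h\,d\mu$. By symmetry this is $O(\beta)\,\mu\{|\bar Y|\le Y+\frac12\}=O(\beta^2)$.

For the nonzero modes we use Lemma \ref{l:shape}(c) and the bounds
\[
|h|\ge|d-\bar d|,\qquad|\sin k\vartheta|\le k|\sin\vartheta|\le Ck(\beta+e^{-3\bar d/4}).
\]
The last three terms of \eqref{e:LG} contribute at most $C\beta\sum_{l\ge0}e^{-|d-l|}e^{-3l/4}\le C\beta^2$. In the first term, the modes $k\ge2$ contribute at most
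\[
C\beta^2+C\sum_{l\ge0}e^{-2|d-l|}e^{-3l/2}\le C\beta^2 ,
\]
and the mode $k=1$ over $\{\bar d>d/2\}$ contributes at most
\[
C\beta^2+C\sum_{l\ge d/2-1}e^{-|d-l|}e^{-3l/2}\le Ce^{-5d/4}.
\]

There remains the mode $k=1$ over $\{\bar d\le d/2\}$. By the two symmetries, its contribution to $\int G_\Theta\,d\mu$ is exactly $-\mathcal A\,\Psi(Y)\sin\Theta$, where
\[
\Psi=\sinh Y-\frac{\tanh y}m\cosh Y,\qquad\mathcal A=\int_{\bar Y>0,\ \bar d\le d/2}\frac{4m(m+\tanh\bar y)}{m^2-1}e^{-\bar Y}\cos\bar\Theta\,d\mu .
\]
The integrand of $\mathcal A$ is positive. The set $\{|\bar s|\le1\}$ gives $\mathcal A\ge ce^{-Y_1}$, while $\mathcal A\le Ce^{-Y_1}\sum_le^le^{-3l/2}\le Ce^{-Y_1}$. Also $\Psi'+2\Psi\tanh Y\approx\cosh Y$. So this part contributes $-\mathcal H$ to $LF$, where $\mathcal H\approx e^{-d}$.

\emph{Step 2: the regular terms for $|h|\le\frac12$.} Here $d\mu\le C\beta\,d\bar Y$ on each wall, and $|\sin\vartheta|\le C\beta$. On the opposite wall $G_0$ is smooth and even in $\vartheta-\pi$. On the same wall $G_0+\log(\vartheta^2+h^2)$ is smooth and even in $\vartheta$. For these smooth kernels \eqref{e:LG} is $O(\beta)$, so they contribute $O(\beta^2)$.

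By \eqref{e:rk}, the first and second derivatives of $G_1$ are $O(\log(1/|h|))$. Using $|\sin k\vartheta|\le(k|\sin\vartheta|)^{3/4}$, we also get
\[
|\partial_\Theta G_1|+|\partial_\Theta\partial_YG_1|\le C\beta^{3/4}|h|^{-3/4}.
\]
So $G_1$ contributes $O(\beta^{7/4})=O(e^{-5d/4})$.

\emph{Step 3: the singular term.} Let $\alpha=(\eta(\bar Y)-\eta(Y))/h$ and $E=2(\alpha-p)-hp'$, both of which are $O(\beta)$. The kernel $-\log(\vartheta^2+h^2)$ contributes $-2K$ to $G_\Theta+pG_Y$, where $K=\frac{\alpha-p}{h(1+\alpha^2)}$. Differentiating with $\bar Y$ fixed,
\[
LK=\frac1{h^2(1+\alpha^2)}\Big[E(1+h\tanh Y)+h^2p'\tanh Y-\frac{\alpha(E+hp')^2}{2(1+\alpha^2)}\Big].
\]
Hence $LK=\Lambda E/h^2+O(\beta)$ for some $\Lambda\in[\frac14,2]$. Now $\alpha$ is the average of $p$ between $Y$ and $\bar Y$. So $E\le C\beta h^2$ in the upper case and $E\ge0$ in the lower case. The contribution to $LF$ is therefore at least $-C\beta^2$ in the upper case, and at most $C\beta^2$ in the lower case.

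\emph{Step 4: the drift.} We have $L(Up)=U(p'+2p\tanh Y)+U'p/m$. In the lower case this is $O(e^{-2d})$. In the upper case, Lemma \ref{l:H}(a) shows that it is at least $c\beta(1+Y)/m$. This is at least $c\beta/(1+d)$, since $(1+Y)(1+d)\ge Y_1\ge m$. Altogether,
\[
LF\ge\frac{ce^{-3d/4}}{1+d}-Ce^{-d}\ \text{ (upper case)},\qquad LF\le-ce^{-d}+Ce^{-5d/4}\ \text{ (lower case)}.
\]
This proves \eqref{e:claim} once $d_0$ is large.

\emph{Step 5: the equation.} On the wall $\tan\sigma=\cos\eta/\sinh Y$. Put
\[
J=\cos\eta\cosh Y+p\sin\eta\sinh Y=\frac{\cosh^2Y}{1+w^2}\Big|\frac{d\sigma}{dY}\Big| .
\]
By \eqref{e:flux}, $J\V=-F\cosh^2Y$. Multiplying \eqref{e:H} by $J$ and differentiating in $Y$ gives
\begin{equation}\label{e:walleq}
\varepsilon(J\D w)'-\tau\cosh^2Y\,LF+(1-\tau)(J\T)'=0 .
\end{equation}
We have
\[
J\T=\frac{J}{(\cosh^2Y-\sin^2\eta)^{1/2}}\,(\hat a\sinh Y-\sin\eta).
\]
The first factor is $1+O(\beta^2)$ and has derivative $O(\beta^2)$. So $(J\T)'=\hat a\cosh Y-p+O(\beta^3)$, where $\hat a\cosh Y\approx e^{-d}$. This is at most $-ce^{-d}$ in the upper case and at least $ce^{-d}$ in the lower case.

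Finally, $q=p/J$ is increasing in $p$. By \eqref{e:Dw}, $J\D w=A_1p'+A_2$, where $A_1>0$ and $A_2$ are smooth functions of $(Y,\eta,p)$. The one-sided bound on $p''$ at the contact point gives $(J\D w)'\le C_m$ in the upper case and $(J\D w)'\ge-C_m$ in the lower case. Since $e^{-d}\ge c_m$, both cases contradict \eqref{e:walleq} for small $\varepsilon$.
\end{proof}

\begin{lemma}[The slope at the tips]\label{l:tip}
A solution $w\in\overline\OO$ of \eqref{e:H} satisfies \textup{(ii)} strictly.
\end{lemma}

\begin{proof}
Suppose that $\partial_2w=\delta$ at some $\sigma\in[0,\pi/2]$. The case $\partial_2w=-\delta$ is the same with all signs reversed. By Lemma \ref{l:shape}(b), this point has $|s|\le S$ for some $S=S(\delta)$, so $\sigma=o(1)$. As $\partial_2w$ has a maximum, \eqref{e:Dw} gives
\[
\D w=0,\qquad\partial_\sigma N=0,\qquad\partial_\sigma\D w\le0 .
\]
Also $\partial_\sigma\T=-\delta\cos\sigma+(q-\hat a)\sin\sigma<0$. It remains to show that $\partial_\sigma\V<0$, since then the derivative of \eqref{e:H} gives a contradiction.

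Let $e$ be the unit tangent to $\Gamma$ in the direction of increasing $\sigma$. By \eqref{e:V},
\begin{equation}\label{e:dV}
\frac{d\V}{d\ell}=-\int\frac{(1+(Z\cdot\bar Z)^2)(e\cdot\bar Z)(N\cdot\bar Z)}{|Z\times\bar Z|^4}\,d\mu-\nabla^2_{S^2}H(e,N).
\end{equation}
By Lemma \ref{l:H}(c), the last term has size at most $C(\kappa+o(1))a^{-2}$.

Up to a factor comparable to one, $N\cdot\bar Z$ equals $\nabla w(\xi)\cdot\bar\xi-w(\bar\xi)$. This function of $\bar\xi$ is nondecreasing in $\bar\xi_2$, vanishes on the line $\R\xi$, and has Lipschitz constant $O(\delta)$. So $N\cdot\bar Z$ has the sign of $\sin(\bar\sigma-\sigma)$, and $|N\cdot\bar Z|\le C\delta|Z\times\bar Z|$. It follows that $|e\cdot\bar Z|\ge\frac12|Z\times\bar Z|$. By continuity, $e\cdot\bar Z$ also has the sign of $\sin(\bar\sigma-\sigma)$. The integrand in \eqref{e:dV} is therefore at least $|N\cdot\bar Z|/(2|Z\times\bar Z|^3)$.

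Now restrict to $1\le|\bar s|\le2$, where $|Z\times\bar Z|\le C\br Sa$. If $\bar Z^*$ is the mirror image of $\bar Z$, then
\[
|N\cdot\bar Z|+|N\cdot\bar Z^*|\ge2\delta|\bar Z_2|\ge c\delta a .
\]
By Lemma \ref{l:shape}(c), the integral in \eqref{e:dV} is at least $c\delta\br S^{-3}a^{-2}$. Thus $\partial_\sigma\V<0$ when $\kappa$ is small in terms of $\delta$.
\end{proof}

\begin{lemma}[The height]\label{l:height}
A solution $w\in\overline\OO$ of \eqref{e:H} satisfies \textup{(i)} strictly.
\end{lemma}

\begin{proof}
Fix $S$ and consider a point of the upper half of $\Gamma$ with $|s|\le S$. For a function $v$, put
\[
\mathcal R_v(\bar s)=\frac{v(\bar s)-v(s)-v'(s)(\bar s-s)}{(\bar s-s)^2}.
\]
In \eqref{e:V}, the vector $Z$ is parallel to $(ag,as,1)$ and $N=(-1,g',a(g-sg'))$. So minus the kernel equals $\Lambda\mathcal R_g/a$ with $\Lambda\in[\frac12,2]$ when $|\bar s|\le1/a$, and the kernel is $O(1)$ otherwise. With Lemma \ref{l:H}(c), this gives
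\begin{equation}\label{e:Vtip}
a\V=\int_{|\bar s|\le1/a}\Lambda\mathcal R_g\,d\mu-\lambda\frac{g-sg'}{r^2}+o(1).
\end{equation}

Let $\psi=\gamma\br s$, where $\gamma$ is small in terms of $\kappa$. Since $0<g\le C\br s^{1/4}$, the function $g-\psi$ attains its maximum and $g+\psi$ attains its minimum. Comparing with $s=0$, both do so at points with $\br s\le S:=C\gamma^{-4/3}$. We have
\[
0\le\mathcal R_\psi=\gamma\frac{\br s\br{\bar s}-1-s\bar s}{\br s(\bar s-s)^2}\le C\gamma\frac{\min\{\br s,\br{\bar s}\}}{\br s^2}.
\]
So Lemma \ref{l:shape}(c) gives, at such points,
\begin{equation}\label{e:psi}
\int\mathcal R_\psi\,d\mu\le C\gamma\br s^{1/4-2}\le C\gamma^{2/3}\br s^{-2}.
\end{equation}

Suppose that $y_1=y^*+\kappa$, so that $\lambda\ge c\kappa$ and $\hat a=a/2$. At the maximum of $g-\psi$ we have $\mathcal R_g\le\mathcal R_\psi$, $g\ge1$, and $g-sg'\ge g-\psi\ge1-\gamma$. By \eqref{e:Vtip} and \eqref{e:psi},
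\[
a\V\le(C\gamma^{2/3}-c\kappa)\br s^{-2}+o(1),
\]
so $\V\le-c_m$. Also $\T=a(\frac12-g)\cos\sigma\le-c_m$ and $\D w=g''/(a\cos^3\sigma)\le C_m$. This contradicts \eqref{e:H} for small $\varepsilon$.

Suppose that $y_1=y^*-\kappa$, so that $\lambda\le-c\kappa$ and $\hat a=2a$. At the minimum of $g+\psi$ we have $\mathcal R_g=\mathcal R_{g+\psi}-\mathcal R_\psi$ with $\mathcal R_{g+\psi}\ge0$, and
\[
g\le1,\qquad0<g-sg'=\min(g+\psi)-\gamma/\br s .
\]
If $g-sg'\ge\frac12$, the second term of \eqref{e:Vtip} contributes at least $c\kappa\br s^{-2}$. Otherwise it is still nonnegative, and $\min(g+\psi)\le\frac12+\gamma$. Since $g\ge0.9$ on $[-1,1]$, we then have $\mathcal R_{g+\psi}\ge c\br s^{-2}$ for $|\bar s|\le1$. In either case
\[
a\V\ge(c\kappa-C\gamma^{2/3})\br s^{-2}+o(1).
\]
So $\V\ge c_m$, while $\T\ge c_m$ and $\D w\ge-C_m$. This again contradicts \eqref{e:H}.
\end{proof}

\section{Proof of Theorem \ref{t:cone}}

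Fix $\delta,\kappa$ and a large $m$ as above, and let $\varepsilon$ be small. Equation \eqref{e:H} says that $w=\mathcal K_\tau(w)$, where
\[
\mathcal K_\tau(w)=(1-\varepsilon\D)^{-1}\big[\tau(w+\V[w])+(1-\tau)\hat a\cos\sigma\big].
\]
Intersect $\OO$ with a large ball of $\mathcal X$. By Lemma \ref{l:reg}, $\mathcal K_\tau$ is a compact homotopy on the closure of this set. By Lemmas \ref{l:reg}--\ref{l:height}, it has no fixed point on the boundary.

The map $\mathcal K_0(w)=\hat a\cos\sigma$ takes values in the line $\R\cos\sigma$. For $w=a\cos\sigma$ we have $\partial_2w=0$ and $n=\cosh Y/\cosh Y_1$, so (ii) and (iii) hold. Thus the line meets $\OO$ in the interval of $a$ given by (i), and $a-\hat a$ has opposite signs at the two ends. By the reduction property of the Leray--Schauder degree \cite{Dei}, $I-\mathcal K_0$ has degree $\pm1$. Hence so does $I-\mathcal K_1$, and there is a $w_\varepsilon\in\OO$ with
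\[
\V[w_\varepsilon]=-\varepsilon\D w_\varepsilon .
\]

Let $\Gamma_\varepsilon,\varrho_\varepsilon,\phi_\varepsilon,u_\varepsilon$ be the corresponding curve, density, potential and velocity. Since $b$ is bounded, $\phi_\varepsilon$ is locally bounded. So the vertical axis is removable, and \eqref{e:phi} holds in all of $\R^3$.

Let $\zeta$ be a test function supported away from the axis. By the divergence theorem and \eqref{e:flux},
\[
\int\varrho_\varepsilon u_\varepsilon\cdot\nabla\zeta\,dX=\varepsilon\,\mathcal N_\varepsilon\int_{\Gamma_\varepsilon}\tilde\zeta\,\frac{w_\varepsilon''+w_\varepsilon}{1+w_\varepsilon^2}\,d\sigma .
\]
Here $\tilde\zeta$ is a fixed smooth function on the cylinder, obtained by integrating $\zeta$ along rays and summing over the $m$ sheets. The $w_\varepsilon$ are bounded in $C^1$, so one integration by parts shows that the right side tends to zero with $\varepsilon$.

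The graphs $\Gamma_\varepsilon$ have slope at most $C_m$. Along a subsequence they converge uniformly to a Lipschitz graph, whose cone $f$ satisfies $f(1,0)\ge\sinh(y^*-\kappa)>0$. Then $\varrho_\varepsilon\to\varrho$ in every $L^p_{loc}$ with $p<\infty$. The functions $b_\varepsilon$ are bounded in $C^{1/2}$, so along a further subsequence $\phi_\varepsilon\to\phi$ locally uniformly. By \eqref{e:phi} and the Calder\'on--Zygmund estimate, $u_\varepsilon\to u$ in every $L^p_{loc}$ with $p<\infty$.

Thus \eqref{e:phi} holds in the limit, and $\nabla\cdot(\varrho u)=0$ away from the axis. Near a point of the axis other than the origin, $\varrho$ is constant and $\nabla\cdot u=0$, so the same equation holds there. Finally, $\varrho u$ is homogeneous of degree zero, so a cutoff at scale $R$ about the origin produces an error $O(R^2)$. Hence $\nabla\cdot(\varrho u)=0$ in all of $\R^3$. With $P=-\phi-x_3/2$, this proves Theorem \ref{t:cone}. \qed

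\end{document}
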